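\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage[british]{babel}

\newcommand{\len}{\operatorname{len}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Irrational growth for every generating set]{Irrational growth of a finitely presented linear group \\ for every generating set}
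\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rationality of the growth series of a group may depend on the generating set, so it is natural to ask which groups have at least one generating set with rational growth. Groups of intermediate growth have none, and neither do finitely presented groups with insoluble word problem. This paper shows that a finitely presented group with soluble word problem, and even a linear one, can also have none. The example is an explicit semidirect product $G=\Z^4\rtimes F_2$ which embeds in $\GL_7(\Z)$.

The obstruction comes from a theorem of Valiunas, by which rational growth forces spheres to have size comparable to $n^\alpha\lambda^n$ with $\alpha$ an integer. For every finite generating set of $G$, the spheres are shown to have size $n^\alpha\lambda^n$ up to a power of $\log n$, where $\alpha$ is one of $3/2$, $5/2$, $7/2$ and $11/2$.
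\end{abstract}
\maketitle

\section{Introduction}
\label{s:intro}

Consider a group $G$ generated by a finite set $X$, and write $|g|_X$ for the word length of $g\in G$. The \emph{ball} and the \emph{sphere} of radius $n$ are the sets
\[
B_{G,X}(n):=\{g\in G\mid |g|_X\le n\}\qquad\text{and}\qquad S_{G,X}(n):=\{g\in G\mid |g|_X=n\},
\]
and their sizes are recorded by the \emph{growth series}
\[
s_{G,X}(t):=\sum_{n=0}^\infty |S_{G,X}(n)|\,t^n .
\]
If this series is a rational function, one says that $G$ has \emph{rational growth} with respect to $X$.

Some groups have rational growth for every finite generating set. This holds for virtually abelian groups \cite{benson}, hyperbolic groups \cite{cannon,gromov} and the integral Heisenberg group \cite{duchin}. There are also natural pairs $(G,X)$ with irrational growth series, for instance among wreath products \cite{parry}. However, irrationality for one generating set says little about the others: Stoll \cite{stoll} proved that the five-dimensional Heisenberg group has a transcendental growth series for its standard generators and a rational one for a different choice.

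Much less is known about groups having rational growth for \emph{no} generating set. Two classical sources are listed by Duchin and Shapiro \cite{duchin}. The first consists of the groups of intermediate growth \cite{grigorchuk}, none of which is known to be finitely presented. The second consists of the finitely presented groups with insoluble word problem, whose sphere sizes are not even computable. Neither contains a linear group. Duchin and Shapiro ask whether every nilpotent group has rational growth for some generating set. To the best of the author's knowledge, the same question has been open for finitely generated linear groups, and for finitely presented groups with soluble word problem. For these two classes it is answered here in the negative, by the following group.

\begin{defn}
\label{d:G}
Let $F$ be the free group on $a$ and $b$. Write elements of $K:=\Z^4$ as $(x,y,z)$, where $x=(x_1,x_2)\in\Z^2$ and $y,z\in\Z$, and put $J(x_1,x_2):=(-x_2,x_1)$. Let $F$ act on $K$ by
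\[
a\cdot(x,y,z)=(Jx,\,y,\,-z)\qquad\text{and}\qquad b\cdot(x,y,z)=(x,\,y+x_1,\,z+y).
\]
From now on, $G$ denotes the semidirect product $K\rtimes F$.
\end{defn}

\begin{thm}
\label{t:main}
There is no finite generating set $X$ of $G$ for which $s_{G,X}(t)$ is rational.
\end{thm}

\begin{rmk}
The group $G$ is the fundamental group of a $4$-torus bundle over a wedge of two circles, so it is finitely presented and torsion-free. Its affine action on $\Z^4$ and its projection to $F\le\GL_2(\Z)$ together embed it in $\GL_5(\Z)\times\GL_2(\Z)\le\GL_7(\Z)$. In particular, its word problem is soluble in polynomial time. Note also that both $K$ and $F$ have rational growth for all of their finite generating sets.
\end{rmk}

One cannot expect to compute $s_{G,X}(t)$ for an arbitrary $X$, so an obstruction is needed that survives rough estimates. It is supplied by the following result.

\begin{thm}[Valiunas {\cite[Theorem 1]{valiunas}}]
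\label{t:val}
If an infinite group $H$ has rational growth with respect to a finite generating set $Z$, then for some integer $\alpha\ge0$ and some $\lambda\ge1$ the ratios $|S_{H,Z}(n)|/(n^\alpha\lambda^n)$, $n\ge1$, are bounded away from $0$ and $\infty$.
\end{thm}

In \cite{valiunas} this is applied to graph products: two large commuting subgroups are ruled out because they would raise the exponent $\alpha$. Here the same exponent is studied, and the group is built so that it is never an integer.

\begin{thm}
\label{t:half}
For every finite generating set $X$ of $G$ there exist $\lambda>1$, $\kappa>0$ and $\alpha\in\{\frac32,\frac52,\frac72,\frac{11}2\}$ such that
\[
(\log n)^{-\kappa}\,n^\alpha\lambda^n\le|S_{G,X}(n)|\le(\log n)^{\kappa}\,n^\alpha\lambda^n
\]
for all sufficiently large $n$.
\end{thm}

These bounds determine $\lambda$ and $\alpha$, so Theorem \ref{t:main} follows from Theorems \ref{t:val} and \ref{t:half}.

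The factor $n^\alpha$ counts the almost shortest lifts to $G$ of a typical element of $F$. These lifts nearly fill a box in $K$ with sides $n^\sigma$, $n^\sigma$, $n^\tau$ and $n^{\tau+1/2}$. The numbers $\sigma$ and $\tau$ depend on $X$, but they always lie in $\frac12\Z$. The first two sides agree because of the rotation $J$, and the last two differ by the range of a centred random walk. Hence $\alpha=2\sigma+2\tau+\frac12$.

The proof adapts several known tools. Counting in hyperbolic groups by means of Markov chains and random walks appears in work of Calegari and Fujiwara \cite{calegari} and of Gekhtman, Taylor and Tiozzo \cite{gtt}. The `strands' of subsection \ref{ss:prelim} are the critical nodes of min-plus algebra \cite{bcoq}. Lemma \ref{l:sum} is a quantitative form of the fact that a sum of $d$ continua in independent directions has interior in $\R^d$; see \cite{bjj}. Counting theorems valid for all generating sets have recently been proved for acylindrically hyperbolic groups \cite{choi,dingyang}, but they do not apply to $G$, which has an infinite abelian normal subgroup.

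\begin{rmk}
Half-integer exponents do occur for algebraic series, and this paper does not decide whether $s_{G,X}(t)$ can be algebraic. Nor does it settle the question for nilpotent groups.
\end{rmk}

Section \ref{s:free} describes an arbitrary word metric on $F$ in terms of independent random blocks. Section \ref{s:spheres} uses this description to prove Theorem \ref{t:half}.

\section{Word metrics on a free group}
\label{s:free}

Elements of $F$ are identified with reduced words in $a^{\pm1},b^{\pm1}$, and $\len(w)$ is the number of letters of $w$. A product is called \emph{reduced} if no cancellation occurs in it. Fix a finite symmetric generating set $Y$ of $F$, possibly containing $1$, and write $\|w\|:=|w|_Y$. The functions $\len$ and $\|\cdot\|$ are bounded by constant multiples of each other. Throughout the paper, $C$ and $\varepsilon$ denote positive constants which depend only on the generating set and may change from line to line.

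Let $\chi:F\to\Z/4\Z$ be the exponent sum of $a$ modulo $4$, and let $\Theta:=J\oplus(-1)$, acting on $\Z^2\oplus\Z$. Define $h=(\xi,\eta):F\to\Z^2\oplus\Z$ by
\begin{equation}
\label{e:h}
h(a)=0,\qquad h(b)=((1,0),1),\qquad h(ww')=h(w)+\Theta^{\chi(w)}h(w').
\end{equation}
One has $1+\Theta+\Theta^2+\Theta^3=0$, and the vectors $\Theta^jh(b)$, $0\le j\le3$, span $\R^3$.

Let $R$ be the maximum of $\len$ on $Y$, and let $U:=\{c\in F\mid\len(c)\le R\}$. To each $w\in F$ associate the $U\times U$ integer matrix
\[
M(w)_{cc'}:=\|c^{-1}wc'\|.
\]
All its entries are within $C$ of $\|w\|=M(w)_{11}$. Write $(M\otimes M')_{cc''}:=\min_{c'}(M_{cc'}+M'_{c'c''})$, and write $M+t$ for the result of adding $t$ to every entry of $M$.

\begin{lem}
\label{l:window}
Let $w=w_1w_2$ be a reduced product. Every path from $U$ to $wU$ in the Cayley graph of $(F,Y)$ meets $w_1U$. Consequently,
\[
M(w)=M(w_1)\otimes M(w_2)\qquad\text{and}\qquad\|w\|\ge\|w_1\|+\|w_2\|-C.
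\]
\end{lem}

\begin{proof}
Suppose a path avoids $w_1U$. In the Cayley tree of $(F,\{a,b\})$, join $1$ to the first vertex of the path, each vertex to the next, and the last vertex to $w$. Each of these segments has length at most $R$ and has an endpoint outside $w_1U$, so it misses $w_1$. This is impossible, as $w_1$ lies between $1$ and $w$ in the tree. The formula for $M(w)$ follows by considering geodesics, and it implies the inequality.
\end{proof}

The main result of this section is the following. For a set $\cA$ of words, $\cA^*$ and $\cA^+$ denote the monoid and the semigroup generated by $\cA$.

\begin{prop}
\label{p:blocks}
There exist a number $\lambda>1$, sets $\cA,\cH\subseteq F$ and $\cB\subseteq\cA^+$, an additive function $\ell:\cA^*\to[0,\infty)$ and an integer matrix $E=E\otimes E$ with the following properties.
\begin{enumerate}[(i)]
\item Each word in $\cA$ begins and ends with the letter $a$, and $\cA^*$ is free on $\cA$. No element of $\cB$ is a proper prefix of another, as words over $\cA$.
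\item One has $|\ell(w)-\|w\||\le C$ for $w\in\cA^*$, and $M(w)=E+\ell(w)$ for $w\in\cB^+$. The values of $\ell$ on $\cB$ are positive integers.
\item The weights $\lambda^{-\ell(\beta)}$ form a probability distribution on $\cB$, for which $\EE\,e^{\varepsilon\len(\beta)}<\infty$.
\item Every $w\in F$ is a reduced product $p\beta_1\cdots\beta_lq$ with $l\ge0$, $\beta_i\in\cB$ and $p,q\in\cH$. Moreover, $\sum_{p\in\cH}\lambda^{-\|p\|}e^{\varepsilon\len(p)}<\infty$.
\item The map $\chi$ vanishes on $\cB$, and $\chi(A_\circ)=1$ for some $A_\circ\in\cA$. The random vector $h(\beta)$ has mean zero and non-singular covariance.
\end{enumerate}
\end{prop}

Elements of $\cB$ will be called \emph{blocks}. Random blocks are always independent and distributed as in (iii).

Before proving the Proposition, note a consequence. The number of $w\in\cB^*$ with $\ell(w)=j$ equals $\lambda^j$ times the probability that the sequence $(\ell(\beta_1\cdots\beta_l))_{l\ge0}$ takes the value $j$. This probability is at most $1$. By the renewal theorem \cite[Chapter XIII]{feller}, it has a positive limit along the multiples of $\gcd\ell(\cB)$. Therefore
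\begin{equation}
\label{e:count}
|\{w\in\cB^*\mid\ell(w)\le j\}|\ge\varepsilon\lambda^j\qquad\text{and}\qquad|\{w\in F\mid\|w\|\le j\}|\le C\lambda^j
\end{equation}
for all $j\ge0$. For the second bound (compare \cite{coornaert}) one sums over $p$ and $q$ in (iv), using the inequality
\begin{equation}
\label{e:length}
\|p\beta_1\cdots\beta_lq\|\ge\|p\|+\ell(\beta_1\cdots\beta_l)+\|q\|-C
\end{equation}
given by Lemma \ref{l:window} and (ii).

\begin{proof}[Proof of Proposition \ref{p:blocks}]
\emph{The set $\cA$.} The words beginning and ending with $a$ form a semigroup in which all products are reduced. On it define $\theta(w):=([M(w)],\chi(w))$, where $[M]$ is the class of $M$ up to adding constants. By Lemma \ref{l:window}, $\theta$ is a homomorphism onto a finite semigroup $\cS$. Choose an idempotent $\iota\in\cS$ with $\iota\cS\iota$ as small as possible. Then $\iota\cS\iota$ is a group with identity $\iota$. Indeed, each of its elements has an idempotent power $\iota'$; minimality gives $\iota'\cS\iota'=\iota\cS\iota$, and so $\iota=\iota'\iota=\iota'$.

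Choose $u_0$ with $\theta(u_0)=\iota$, and put $u:=u_0^2$, so that $\chi(u)=0$. Fix $s>2\len(u)$ and let $m:=b^su^2$. The word $m$ ends with $a$ and contains $b^s$ only as a prefix, so two occurrences of $m$ in a word cannot overlap. Let $\cN$ be the set of reduced words not containing $m$. Every reduced word is then uniquely a reduced product $\nu_0m\nu_1\cdots m\nu_j$ with $j\ge0$ and $\nu_i\in\cN$. Define
\[
\cA:=\{u\nu b^su\mid\nu\in\cN\text{ and the product is reduced}\}.
\]
Uniqueness, applied to the words $b^suwu$ with $w\in\cA^*$, shows that $\cA^*$ is free on $\cA$. Since $\theta(\cA)\subseteq\iota\cS\iota$, the set $Q:=\theta(\cA^+)$ is a finite group; put $\theta(1):=\iota$. The word $A_\circ:=uab^su$ lies in $\cA$ and has $\chi(A_\circ)=1$, so $\chi$ induces a surjection $Q\to\Z/4\Z$.

\emph{The function $\ell$.} For $p\in\cA^+$ and $w\in\cA^*$, the difference $\|pw\|-\|p\|$ depends only on $\theta(p)$ and $w$, by Lemma \ref{l:window}. Let $\ell(w)$ be its average over all values $\theta(p)\in Q$. Right multiplication by $\theta(w)$ permutes $Q$, so $\ell(ww')=\ell(w)+\ell(w')$. Lemma \ref{l:window} also gives $|\ell(w)-\|w\||\le C$, and hence
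\[
\ell(w)=\lim_{j\to\infty}\|w^j\|/j\ge\len(w)/R.
\]
As $\iota$ is idempotent, $M(u)\otimes M(u)=M(u)+t$ for an integer $t$. Put $E:=M(u)-t$, so that $E\otimes E=E$. If $w\in\cA^+$ and $\theta(w)=\iota$, then $M(w)=E+t'$ for an integer $t'$. Thus $M(w^j)=E+jt'$, and so $t'=\ell(w)$.

\emph{The number $\lambda$.} Let $\gamma(j)$ be the number of $\nu\in\cN$ with $\|\nu\|\le j$. Cut a word counted by $\gamma(i+j)$ after its longest prefix of $Y$-length at most $i$. Since $\cN$ is closed under taking subwords, Lemma \ref{l:window} gives $\gamma(i+j)\le\gamma(i)\gamma(j+C_1)$ for a fixed integer $C_1$. The sequence $\gamma(j+C_1)$ is therefore submultiplicative. By Fekete's lemma, $\gamma(j+C_1)\ge t_1^{-j}$, where $t_1\in(0,1]$ is the radius of convergence of $\sum\gamma(j)t^j$. It follows that
\[
\sum_{\nu\in\cN}t^{\|\nu\|}=(1-t)\sum_{j\ge0}\gamma(j)t^j
\]
is finite for $0<t<t_1$ and tends to infinity as $t\to t_1$. (If $t_1=1$, use the fact that $\cN$ is infinite.)

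The same holds for $I(t):=\sum_{A\in\cA}t^{\ell(A)}$. Indeed, given $\nu\in\cN$, prepend $b^{-1}$ if $\nu$ begins with $a^{-1}$, and append $a^{-1}$ if $\nu$ ends with $b^{-1}$. The resulting word $\nu'$ lies in $\cN$, the product $u\nu'b^su$ is reduced, and the map $\nu\mapsto\nu'$ is at most four-to-one. Since $I$ is continuous on $(0,t_1)$ and tends to $0$ at $0$, there exists $\lambda>1/t_1$ with $I(1/\lambda)=1$. The weights $\lambda^{-\ell(A)}$ thus form a probability distribution on $\cA$, and for small $\varepsilon$ one has
\begin{equation}
\label{e:tails}
\EE\,e^{\varepsilon\len(A)}<\infty\qquad\text{and}\qquad\sum_{\nu\in\cN}\lambda^{-\|\nu\|}e^{\varepsilon\len(\nu)}<\infty.
\end{equation}

\emph{The sets $\cB$ and $\cH$.} Let $A_1,A_2,\ldots$ be independent with this distribution. Then $\theta(A_1\cdots A_j)$ is an irreducible random walk on $Q$. Its first return time $\varrho\ge1$ to $\iota$ has an exponentially decaying tail. Let $\cB$ be the set of possible values of $A_1\cdots A_\varrho$, and let $\cT$ be the set of possible values of $A_1\cdots A_j$ with $0\le j<\varrho$. Parts (i) and (ii) now hold, and $\PP(A_1\cdots A_\varrho=\beta)=\lambda^{-\ell(\beta)}$ for $\beta\in\cB$. By the Cauchy--Schwarz inequality,
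\[
\sum_{w\in\cT}\lambda^{-\ell(w)}e^{\varepsilon\len(w)}\le\sum_{j\ge0}\bigl(\EE\,e^{2\varepsilon\len(A)}\bigr)^{j/2}\,\PP(\varrho>j)^{1/2}<\infty
\]
for small $\varepsilon$. As $\cB\subseteq\cT\cA$, this and \eqref{e:tails} give (iii). They also give (iv), if $\cH$ consists of $\cN$ and the reduced products in $\cN b^su$ and $\cT u\cN$.

\emph{The vector $h(\beta)$.} The stationary distribution of the walk on $Q$ is uniform, so the expected number of visits to each $g\in Q$ at times $0\le j<\varrho$ is $1$. Hence \eqref{e:h} gives
\[
\EE\,h(\beta)=\EE\sum_{0\le j<\varrho}\Theta^{\chi(A_1\cdots A_j)}h(A_{j+1})=\Bigl(\sum_{g\in Q}\Theta^{\chi(g)}\Bigr)\EE\,h(A)=0,
\]
because $\chi$ maps $Q$ onto $\Z/4\Z$. Finally, if $A\in\cA$ and $\chi(A)=0$, then $A^{|Q|}\in\cB^+$, so $h(A)$ lies in the span of $h(\cB)$. This span therefore contains
\[
h(ua^jba^{8-j}b^su)-h(ua^8b^su)=\Theta^jh(b)\qquad(0\le j\le3),
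\]
and so it is $\R^3$. This proves (v).
\end{proof}

\section{Sizes of spheres}
\label{s:spheres}

Fix a finite generating set $X$ of $G$, which may be assumed symmetric. The results of Section \ref{s:free} will be applied to its image $Y$ in $F$.

\subsection{Preliminaries}
\label{ss:prelim}

Elements of $G$ are written as pairs, with $(v,w)(v',w')=(v+w\cdot v',ww')$, and $w\in F$ is identified with $(0,w)$. Let $e_1,\ldots,e_4$ be the standard basis of $K$. For $v\in K$, write $x(v),y(v),z(v)$ for its components and $|v|$ for its Euclidean norm. The subgroups
\[
K_0:=K,\qquad K_1:=\Z e_3\oplus\Z e_4,\qquad K_2:=\Z e_4
\]
are $F$-invariant. An element $w\in F$ acts by $J^{\chi(w)}$ on $K_0/K_1$, trivially on $K_1/K_2$, and by a sign on $K_2$. The entries of its matrix are therefore at most $C(1+\len(w))^2$ in absolute value, and so
\begin{equation}
\label{e:distortion}
|v|\le C\,|(v,w)|_X^3\qquad\text{for all }(v,w)\in G.
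\end{equation}
If $\chi(w)=\chi(w')=0$, then
\begin{equation}
\label{e:action}
\begin{split}
w\cdot(x,y,z)&=\bigl(x,\ y+\langle\xi(w),x\rangle,\ z+\eta(w)y+\langle\zeta(w),x\rangle\bigr),\\
\zeta(ww')&=\zeta(w)+\zeta(w')+\eta(w)\xi(w')
\end{split}
\end{equation}
for a function $\zeta:\ker\chi\to\Z^2$. To see this, check the first formula on the generators $a^4$ and $a^jba^{-j}$ of $\ker\chi$, and compose.

The shortest lifts of $w\in F$ to $G$ have length $\|w\|$. For $k\ge0$, put
\[
L_k(w):=\{v\in K\mid |(v,w)|_X\le\|w\|+k\},
\]
so that
\begin{equation}
\label{e:ball}
|B_{G,X}(n)|=\sum_{\|w\|\le n}|L_{n-\|w\|}(w)|.
\end{equation}

For $w\in\cB^+$ and $c,c'\in U$, define the non-empty set
\[
V_{cc'}(w):=\{v\in K\mid |c^{-1}(v,w)c'|_X=\ell(w)+E_{cc'}\}.
\]
It records the lifts of the geodesics from $c$ to $wc'$. Let $V(w)$ be the union of these sets over all $c$ and $c'$. Then
\begin{equation}
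\label{e:split}
V(w)\subseteq L_C(w)\qquad\text{and}\qquad V(ww')\subseteq V(w)+w\cdot V(w')
\end{equation}
for $w,w'\in\cB^+$. The second inclusion holds because a geodesic from $U$ to $ww'U$ can be cut at a point of $wU$.

Since $E=E\otimes E$, one has $E_{cc}\le2E_{cc}$, that is, $E_{cc}\ge0$. Call $c\in U$ a \emph{strand} if $E_{cc}=0$, and in that case write $V_c:=V_{cc}$. As $\ell$ is additive, every strand satisfies
\begin{equation}
\label{e:join}
V_c(w)+w\cdot V_c(w')\subseteq V_c(ww').
\end{equation}
The next Lemma says that an almost shortest lift follows strands, with few interruptions.

\begin{lem}
\label{l:decomp}
Let $w=p\beta_1\cdots\beta_lq$ be a reduced product, with $p,q\in F$ and $\beta_i\in\cB$, and let $v\in L_k(w)$. Then $(v,w)=(v_1,w_1)\cdots(v_r,w_r)$, where $r\le C(k+1)$, $w_1=p$, $w_r=q$, and $w_2,\ldots,w_{r-1}$ are obtained by grouping consecutive blocks. Each factor is of one of two kinds:
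\begin{enumerate}[(i)]
\item a \emph{strand factor}: $1<i<r$ and $v_i\in V_c(w_i)$ for some strand $c$;
\item a \emph{short factor}: $w_i$ is $p$, $q$ or a single block, and $|v_i|\le C(\len(w_i)+k+1)^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Project a geodesic word for $(v,w)$ to a path from $1$ to $w$ in the Cayley graph of $(F,Y)$. The length of any subpath exceeds the distance between its endpoints by at most $k$. By Lemma \ref{l:window}, there are times $t_0\le\cdots\le t_l$ at which the path is at points $p\beta_1\cdots\beta_ic_i$ with $c_i\in U$. The integers $s_i:=t_i-\ell(\beta_1\cdots\beta_i)$ lie between $\|p\|-C$ and $\|p\|+k+C$. Hence the pairs $(c_i,s_i)$ take at most $C(k+1)$ values.

Starting from the index $0$, jump to the last index carrying the same pair, advance by one, and repeat until $l$ is reached. No pair is used in two rounds, so there are at most $C(k+1)$ moves. Cut the geodesic word at the times $t_i$ for the indices visited. To the piece $g$ between $t_i$ and $t_j$ associate the factor $c_igc_j^{-1}$, which projects to $w':=\beta_{i+1}\cdots\beta_j$. To the first and last pieces associate $gc_0^{-1}$ and $c_lg$. The product of these factors is $(v,w)$.

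For a jump from $i$ to $j>i$, with $c:=c_i=c_j$, one has
\[
\ell(w')+E_{cc}\le|g|_X=t_j-t_i=\ell(w').
\]
Thus $c$ is a strand and the factor is a strand factor. Every other factor $(v_i,w_i)$ has length at most $\|w_i\|+k+C$, and so it is short by \eqref{e:distortion}.
\end{proof}

Taking $k=0$ and $l$ large shows that strands exist; fix one and call it $o$. For each strand $c$ and each block $\beta$, choose $\varphi_c(\beta)\in V_c(\beta)$. Extend $\varphi_c$ to $\cB^*$ by
\[
\varphi_c(1)=0,\qquad\varphi_c(ww')=\varphi_c(w)+w\cdot\varphi_c(w').
\]
Then $\varphi_c(w)\in V_c(w)$ for $w\in\cB^+$ by \eqref{e:join}, and $|\varphi_c(\beta)|\le C\len(\beta)^3$ by \eqref{e:distortion}. The function $x\circ\varphi_c$ is additive on $\cB^*$.

Say that a component $f\in\{x,y\}$ has a \emph{tie} if it is non-constant on $V_c(w)$ for some strand $c$ and some $w\in\cB^+$. Say that $f$ has a \emph{drift} if $\EE f(\varphi_c(\beta))$ depends on the strand $c$. Call $X$ \emph{rigid} if $x$ has no tie and $x\circ\varphi_c$ is the same function for all strands $c$. In the rigid case, $\varphi_c-\varphi_{c'}$ takes values in $K_1$, and so $y\circ(\varphi_c-\varphi_{c'})$ is additive. Exactly one of the following four cases occurs; the table defines $\sigma$, $\tau$ and $\alpha$.
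\begin{center}
\medskip
\begin{tabular}{c|l|ccc}
Case & Condition & $\sigma$ & $\tau$ & $\alpha$\\ \hline
I & $x$ has a tie or a drift & $1$ & $3/2$ & $11/2$\\
II & $x$ has neither, but $X$ is not rigid & $1/2$ & $1$ & $7/2$\\
III & $X$ is rigid, and $y$ has a tie or a drift & $0$ & $1$ & $5/2$\\
IV & $X$ is rigid, and $y$ has neither & $0$ & $1/2$ & $3/2$
\end{tabular}
\medskip
\end{center}
In all cases $\alpha=2\sigma+2\tau+\frac12$ and $\tau\ge\sigma+\frac12$.

\begin{ex}
Let $X$ consist of $a,b,e_1,\ldots,e_4$ and their inverses. Geodesics of $F$ are then reduced words, each has a unique lift, and $V_c(w)=\{0\}$. This is Case IV. If $(e_3,a)^{\pm1}$ is added to $X$, then all lifts of geodesics lie in $K_1\rtimes F$, and the two lifts of $a$ give $y$ a tie. This is Case III. Adding $(e_1,a)^{\pm1}$ gives $x$ a tie, which is Case I. So the exponent in Theorem \ref{t:half} does depend on $X$.
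\end{ex}

From now on $n$ is a large integer. The notation $A\lesssim B$ means that $A\le(\log n)^\kappa B$ for $n\ge n_0$, where $\kappa$ and $n_0$ depend only on $X$. The rest of the proof has three steps:
\begin{enumerate}[(i)]
\item enclosing $L_k(w)$ in a box, for all but very few $w$ (subsection \ref{ss:upper});
\item finding sequences in $L_k(w)$ which travel far in small steps (subsection \ref{ss:chains});
\item adding seven such sequences together so as to nearly fill the box (subsection \ref{ss:lower}).
\end{enumerate}

\subsection{An upper bound}
\label{ss:upper}

Consider the following finite list of real functions on $\cB$: the coordinates of $h$, and those coordinates of the differences $\varphi_c-\varphi_o$ which have mean zero. Call a sequence of blocks $\beta_1,\ldots,\beta_l$ with $l\le2n$ \emph{typical} if $\len(\beta_i)\le(\log n)^2$ for all $i$, and
\[
|f(\beta_{i+1})+\cdots+f(\beta_j)|\le(\log n)^8\sqrt{j-i}
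\]
for all $0\le i<j\le l$ and all $f$ in the list.

\begin{lem}
\label{l:typical}
A sequence of $l\le2n$ random blocks fails to be typical with probability at most $Ce^{-\varepsilon(\log n)^2}$.
\end{lem}

\begin{proof}
The condition on lengths is handled by Proposition \ref{p:blocks}(iii). Redefine each $f$ to be zero on blocks longer than $(\log n)^2$. The new function is bounded by $C(\log n)^6$, and its mean is at most $1/n$ in absolute value for large $n$. By Hoeffding's inequality \cite{hoeffding}, a sum of $t$ independent variables bounded by $A$ deviates from its mean by more than $s$ with probability at most $2\exp(-s^2/(2tA^2))$. So each of the at most $Cn^2$ inequalities fails for the new function with probability at most $2e^{-\varepsilon(\log n)^4}$.
\end{proof}

\begin{lem}
\label{l:box}
Let $w\in\cB^+$ be a product of at most $t$ consecutive terms of a typical sequence. Let $v\in V(w)$ and $d:=v-\varphi_o(w)$. Then
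\[
|h(w)|\lesssim t^{1/2},\quad|\zeta(w)|\lesssim t,\qquad|x(d)|\lesssim t^\sigma,\quad|y(d)|\lesssim t^\tau,\quad|z(d)|\lesssim t^{\tau+1/2}.
\]
\end{lem}

\begin{proof}
It is enough to consider powers of two $t\le4n$. If numbers $r_t$ satisfy $r_1\lesssim1$ and $r_{2t}-2r_t\lesssim t^\mu$, then dividing by $2t$ and summing over the dyadic scales gives
\begin{equation}
\label{e:double}
r_t\lesssim t^{\max\{1,\mu\}}.
\end{equation}
The bound on $h$ is part of typicality. The bound on $\zeta$ follows from \eqref{e:action} and \eqref{e:double}, applied to the maximum of $|\zeta(w)|$ with $\mu=1$.

Let $\mathsf x_t,\mathsf y_t,\mathsf z_t$ be the maxima of $|x(d)|,|y(d)|,|z(d)|$ over all $w$ and $v$ as in the statement, for the given sequence. For $t=1$ they are $\lesssim1$ by \eqref{e:distortion}. By \eqref{e:action} and \eqref{e:split},
\begin{equation}
\label{e:rec}
\mathsf x_{2t}\le2\mathsf x_t,\qquad\mathsf y_{2t}-2\mathsf y_t\lesssim t^{1/2}\mathsf x_t,\qquad\mathsf z_{2t}-2\mathsf z_t\lesssim t^{1/2}\mathsf y_t+t\,\mathsf x_t.
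\end{equation}
Moreover, Lemma \ref{l:decomp} with $p=q=1$ and $k=C$ gives
\begin{equation}
\label{e:sumd}
d=\sum_{i=1}^r(w_1\cdots w_{i-1})\cdot d_i,\qquad\text{where }d_i:=v_i-\varphi_o(w_i)\text{ and }r\le C.
\end{equation}
Short factors have $|d_i|\lesssim1$.

Consider $x$ first. In Case I, the bound $\mathsf x_t\lesssim t$ follows from \eqref{e:rec}. In the other cases $x$ has no tie, so a strand factor has $x(d_i)=x(\varphi_c(w_i)-\varphi_o(w_i))$. In Case II this is $\lesssim t^{1/2}$ in norm by typicality, as $x$ has no drift. In Cases III and IV it is zero. Thus $\mathsf x_t\lesssim t^\sigma$ by \eqref{e:sumd}.

Next consider $y$. From \eqref{e:double} and \eqref{e:rec} one obtains $\mathsf y_t\lesssim t^{\max\{1,\sigma+1/2\}}$, which is the required bound in Cases I--III. In Case IV, a strand factor has $d_i\in K_1$ and
\[
|y(d_i)|=|y(\varphi_c(w_i)-\varphi_o(w_i))|\lesssim t^{1/2},
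\]
since $y$ has no tie and no drift. The action of $w_1\cdots w_{i-1}$ does not change this component. A short factor contributes $\lesssim t^{1/2}$ to $|y(d)|$, by \eqref{e:action}. Thus $\mathsf y_t\lesssim t^\tau$ in every case.

Finally, $\mathsf z_{2t}-2\mathsf z_t\lesssim t^{\tau+1/2}$ because $\tau\ge\sigma+\frac12$. As $\tau+\frac12\ge1$, the last bound follows from \eqref{e:double}.
\end{proof}

\begin{prop}
\label{p:upper}
One has $|B_{G,X}(n)|\lesssim n^\alpha\lambda^n$.
\end{prop}

\begin{proof}
For each $w\in F$ with $\|w\|\le n$, fix an expression $w=p\beta_1\cdots\beta_lq$ as in Proposition \ref{p:blocks}(iv). By \eqref{e:length}, one has $l\le2n$. Call $w$ \emph{good} if $\len(p),\len(q)\le(\log n)^2$ and the sequence of blocks is typical. By \eqref{e:length}, Proposition \ref{p:blocks}(iv) and Lemma \ref{l:typical}, the number of other $w$ is at most
\[
\lambda^n\sum_{w\text{ not good}}\lambda^{-\|w\|}\le C(2n+1)\lambda^ne^{-\varepsilon(\log n)^2}.
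\]
Each of them contributes at most $Cn^{12}$ to \eqref{e:ball}, by \eqref{e:distortion}. Their total contribution is therefore at most $C\lambda^n$.

Now let $w$ be good, and consider the norm
\[
N(x,y,z):=\max\{n^{-\sigma}|x|,\ n^{-\tau}|y|,\ n^{-\tau-1/2}|z|\}.
\]
Each product $\beta_1\cdots\beta_j$ has operator norm $\lesssim1$ for $N$, by \eqref{e:action}, Lemma \ref{l:box} and the inequality $\tau\ge\sigma+\frac12$. For $v\in L_k(w)$, Lemma \ref{l:decomp} gives
\[
p^{-1}\cdot v-\varphi_o(\beta_1\cdots\beta_l)=p^{-1}\cdot v_1+\sum_{i=2}^{r-1}(w_2\cdots w_{i-1})\cdot(v_i-\varphi_o(w_i))+(\beta_1\cdots\beta_l)\cdot v_r.
\]
There are at most $C(k+1)$ terms on the right. Those from strand factors have $N$-norm $\lesssim1$ by Lemma \ref{l:box}, and those from short factors have $N$-norm $\lesssim(k+1)^3$. So $p^{-1}\cdot L_k(w)$ lies in an $N$-ball of radius $\lesssim(k+1)^4$. Counting lattice points,
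\[
|L_k(w)|\lesssim(k+1)^{16}n^{2\sigma+2\tau+1/2}=(k+1)^{16}n^\alpha.
\]
By \eqref{e:count}, the good $w$ contribute $\lesssim n^\alpha\sum_{k\ge0}(k+1)^{16}\lambda^{n-k}\lesssim n^\alpha\lambda^n$ to \eqref{e:ball}.
\end{proof}

\subsection{Chains of lifts}
\label{ss:chains}

Define norms on $K_0$, $K_1$ and $K_2$, respectively, by
\[
N_0:=\max\Bigl\{|x_1|,|x_2|,\frac{|y|}{\sqrt n},\frac{|z|}n\Bigr\},\qquad N_1:=\max\Bigl\{|y|,\frac{|z|}{\sqrt n}\Bigr\},\qquad N_2:=|z|.
\]
By \eqref{e:action} and Lemma \ref{l:box}, one has
\begin{equation}
\label{e:op}
N_i(w\cdot v)\lesssim N_i(v)\qquad(v\in K_i)
\end{equation}
whenever $w$ is a product of consecutive terms of a typical sequence. The same holds for the fixed word $w=A_\circ$.

A \emph{stretch} is a product $W=\beta_1\cdots\beta_n$ of $n$ random blocks; it is called typical if its sequence of blocks is. Write $W[j]:=\beta_1\cdots\beta_j$. By Proposition \ref{p:blocks}(v) and the central limit theorem, $h(W)/\sqrt n$ converges in distribution to a non-degenerate Gaussian. Consequently, for large $n$,
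\begin{equation}
\label{e:clt}
\PP\bigl(|h(W)/\sqrt n-\omega|\le1\bigr)\ge\varepsilon\qquad\text{for all }\omega\in\R^3\text{ with }|\omega|\le4.
\end{equation}
The bound is uniform because each of these unit balls contains one of finitely many fixed balls of radius $\frac12$.

Let $k_0$ be a sufficiently large constant. A \emph{chain of level $i$} over $W$ is a finite sequence in $L_{k_0}(W)$ whose consecutive differences lie in $K_i$ and have $N_i$-norm $\lesssim1$. The \emph{displacement} $\delta$ of a sequence is its last term minus its first.

\begin{lem}
\label{l:chains}
For large $n$ and for each of the following types, with probability at least $\varepsilon$ a stretch $W$ is typical and has a chain of that type:
\begin{enumerate}[(a)]
\item level $2$, of $N_1$-diameter $\lesssim1$, with $|z(\delta)|\ge\sqrt n$;
\item level $1$, of $N_0$-diameter $\lesssim1$, with $|y(\delta)|\ge\sqrt n$;
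\item in Case III: level $1$, with $|y(\delta)|\ge\varepsilon n$;
\item in Cases I and II: level $0$, with $|x(\delta)|\ge\varepsilon n^\sigma$, and with $x(\delta)$ in a sector of angle $\pi/4$ which does not depend on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Typicality fails with probability tending to zero, so it may be imposed on any event whose probability is bounded away from zero. The condition on the sector in (d) may be imposed at the end, by choosing the most likely of eight sectors.

For strands $c,c'$ and $d\in\{0,e_1,e_3\}$, consider the sequence
\[
v_j:=\varphi_c(W[j])+W[j]\cdot d+W[j]\cdot\varphi_{c'}(\beta_{j+1}\cdots\beta_n)\qquad(0\le j\le n).
\]
The element $(v_j,W)$ is a product of three elements, of lengths at most $\ell(W[j])+C$, $C$ and $\ell(\beta_{j+1}\cdots\beta_n)+C$. Hence $v_j\in L_{k_0}(W)$. Moreover,
\begin{align*}
v_j-v_{j-1}&=W[j-1]\cdot\bigl(\varphi_c(\beta_j)-\varphi_{c'}(\beta_j)+\beta_j\cdot d-d\bigr),\\
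\delta&=\varphi_c(W)-\varphi_{c'}(W)+W\cdot d-d.
\end{align*}
For typical $W$ the vector in brackets has norm $\lesssim1$. If it always lies in $K_i$, then $(v_j)$ is a chain of level $i$, by \eqref{e:op}.

Take $c=c'=o$. The choice $d=e_3$ gives a chain of level $2$ with $z(\delta)=\eta(W)$. The choice $d=e_1$ gives a chain of level $1$ with $y(\delta)$ equal to the first coordinate of $\xi(W)$. In both cases $v_j=\varphi_o(W)+W[j]\cdot d$, so the diameter is bounded by \eqref{e:op}. Now (a) and (b) follow from \eqref{e:clt}.

For (c) put $f=y$, and for (d) put $f=x$. Take $d=0$. The resulting chain has the required level, using rigidity for (c). Also, $f(\delta)$ is a sum of $n$ independent copies of $f(\varphi_c(\beta)-\varphi_{c'}(\beta))$. If $f$ has a drift, choose $c,c'$ so that the mean is non-zero, and apply the law of large numbers. In Case II, choose them so that this centred variable is not identically zero, and apply the central limit theorem.

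It remains to treat a tie. Let $v,v'\in V_c(w_0)$ with $f(v)\ne f(v')$, where $w_0$ is a product of $s$ blocks. Split $W$ into consecutive groups of $s$ blocks and a remainder. With probability tending to $1$, at least $\varepsilon n$ of the groups equal $w_0$. Use $v$ on each such group and $\varphi_c$ on all other blocks; by \eqref{e:join} this gives an element of $V_c(W)\subseteq L_{k_0}(W)$. Now replace $v$ by $v'$ on one group at a time. Each replacement adds a vector of the form $W[j]\cdot(v'-v)$, where $v'-v\in K_1$ in Case III. It therefore changes $f$ by exactly $f(v'-v)$, and one obtains the required chain.
\end{proof}

Chains will be added together by means of the following observation.

\begin{lem}
\label{l:sum}
Give $\R^d$ the supremum norm. Let $\cC_1,\ldots,\cC_d$ be finite sequences in $\R^d$ with consecutive terms at distance at most $r$, and with displacements $\delta_1,\ldots,\delta_d$. Then the sumset $\cC_1+\cdots+\cC_d$ contains at least
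\[
\frac{|\det(\delta_1,\ldots,\delta_d)|}{(2(d+1)r)^d}
\]
points at pairwise distances greater than $r$.
\end{lem}

\begin{proof}
One may assume that the $\delta_i$ are a basis of a lattice $\Lambda$, and that each sequence starts at $0$. Interpolate $\cC_i$ linearly to a path $\gamma_i:[0,1]\to\R^d$. The formula $(t_i)\mapsto\sum_i\gamma_i(t_i)$ defines a continuous map $\R^d/\Z^d\to\R^d/\Lambda$. It is homotopic, along straight lines, to the homeomorphism $(t_i)\mapsto\sum_it_i\delta_i$. It thus has non-zero degree and is surjective. Hence the compact set $\sum_i\gamma_i([0,1])$ has volume at least $|\det(\delta_1,\ldots,\delta_d)|$.

Choose a maximal subset of the sumset with pairwise distances greater than $r$. Every point of $\sum_i\gamma_i([0,1])$ is within $dr$ of the sumset, and so within $(d+1)r$ of this subset. Comparing volumes gives the result.
\end{proof}

Large determinants will be produced by inserting extra stretches between the chains.

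\begin{lem}
\label{l:spacer}
Let $T,T'$ be independent stretches, let $\delta\in K$, and let $f:K\to\R$ be a homomorphism. For large $n$, each of the following inequalities holds with probability at least $\varepsilon$, uniformly in $\delta$ and $f$:
\begin{enumerate}[(i)]
\item $|f(T\cdot\delta)|\ge|f(e_4)|\,|y(\delta)|\sqrt n$, provided that $\delta\in K_1$;
\item $|f(T\cdot\delta)|\ge|f(e_3)|\,|x(\delta)|\sqrt n$, provided that $f(e_4)=0$;
\item $|f(TT'\cdot\delta)|\ge|f(e_4)|\,|x(\delta)|\,n$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x(\delta)=|x(\delta)|\,\hat x$ with $\hat x$ a unit vector. In (i), one has
\[
f(T\cdot\delta)=f(\delta)+f(e_4)\,y(\delta)\,\eta(T).
\]
Apply \eqref{e:clt} with $\omega=(0,\pm2)$, choosing the sign so that the two summands do not have opposite signs. In (ii), one has $f(T\cdot\delta)=f(\delta)+f(e_3)\langle\xi(T),x(\delta)\rangle$, and the same argument works with $\omega=(\pm2\hat x,0)$.

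For (iii), it follows from \eqref{e:action} that
\[
f(TT'\cdot\delta)-f(T'T\cdot\delta)=f(e_4)\,|x(\delta)|\,\bigl\langle\eta(T)\xi(T')-\eta(T')\xi(T),\,\hat x\bigr\rangle.
\]
Apply \eqref{e:clt} to $T$ with $\omega=(0,4)$ and to $T'$ with $\omega=(2\hat x,0)$. With probability bounded away from zero, the inner product is at least $3n-n=2n$. On that event, the inequality in (iii) holds for $TT'$ or for $T'T$. These two products have the same distribution, so (iii) follows.
\end{proof}

\subsection{A lower bound}
\label{ss:lower}

Let $W_1,\ldots,W_7,T_1,\ldots,T_4$ be independent stretches, and consider the random word
\begin{equation}
\label{e:word}
w:=W_1\;W_2T_1W_3\;W_4A_\circ W_5T_2W_6T_3T_4W_7\in\cA^+.
\end{equation}

\begin{prop}
\label{p:lower}
There is a constant $k_1$ such that, for large $n$, with probability at least $\varepsilon$ one has both $|L_{k_1}(w)|\gtrsim n^\alpha$ and $\ell(w)\le Cn$.
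\end{prop}

\begin{proof}
By Lemma \ref{l:chains}, with probability bounded away from zero all the $W_i$ are typical and have chains $\cC_i$ as follows.
\begin{itemize}
\item $\cC_1$ has type (a).
\item $\cC_2$ and $\cC_3$ have type (c) in Case III, and type (b) otherwise.
\item $\cC_4,\ldots,\cC_7$ have type (d) in Cases I and II, and are single points otherwise.
\end{itemize}
Condition on such $W_1,\ldots,W_7$, and fix the chains. Let $\delta_i$ be the displacement of $\cC_i$, let $p_i$ be the part of \eqref{e:word} preceding $W_i$, and put $d_i:=p_i\cdot\delta_i$. The stretches $T_j$ will now be revealed in order.

Let $D$ be the determinant of $d_2,d_3$ in $K_1\cong\Z^2$. The homomorphism $f(v):=\det(d_2,W_1W_2\cdot v)$ on $K_1$, extended arbitrarily to $K$, has $|f(e_4)|=|y(\delta_2)|$ and $f(T_1\cdot\delta_3)=D$. By Lemma \ref{l:spacer}(i), with probability at least $\varepsilon$,
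\begin{equation}
\label{e:D}
|D|\ge|y(\delta_2)|\,|y(\delta_3)|\sqrt n.
\end{equation}

In Cases I and II, for $j\in\{2,3,4\}$, let $D_j$ be the determinant formed by the first $j$ coordinates of $d_4,\ldots,d_{3+j}$. Since $\chi(p_4)=0$ and $\chi(p_5)=1$, the condition on the sector gives
\[
D_2=\det\bigl(x(\delta_4),Jx(\delta_5)\bigr)=\langle x(\delta_4),x(\delta_5)\rangle\ge\varepsilon n^{2\sigma}.
\]
Given $T_1$, one has $D_3=f(T_2\cdot\delta_6)$ for a homomorphism $f$ with $f(e_4)=0$ and $|f(e_3)|=|D_2|$. Given $T_1$ and $T_2$, one has $D_4=f(T_3T_4\cdot\delta_7)$ for a homomorphism $f$ with $|f(e_4)|=|D_3|$. By Lemma \ref{l:spacer}(ii) and (iii), with conditional probability bounded away from zero,
\begin{equation}
\label{e:D4}
|D_4|\ge|D_2|\,|x(\delta_6)|\,|x(\delta_7)|\,n^{3/2}\ge\varepsilon n^{4\sigma+3/2}.
\end{equation}
With probability tending to $1$, all the $T_j$ are typical and, by the law of large numbers, $\ell(w)\le Cn$. So all the conditions above hold together with probability at least $\varepsilon$. Assume that they do.

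Choose a lift of each $W_i$ from $\cC_i$, and fix shortest lifts of the other five factors of \eqref{e:word}. By Lemma \ref{l:window}, the product of these lifts has length at most $\|w\|+k_1$ for a constant $k_1$. Thus $L_{k_1}(w)$ contains a translate of $p_1\cdot\cC_1+\cdots+p_7\cdot\cC_7$. By \eqref{e:op}, the bounds on steps and diameters of $\cC_i$ remain valid for $p_i\cdot\cC_i$. Let $r$ be a power of $\log n$ which exceeds the sum of all these bounds.

Let $P_2$ be the set of terms of $p_1\cdot\cC_1$. Then $|P_2|\ge\sqrt n/r$, and $P_2$ has $N_1$-diameter at most $r$. Next, apply Lemma \ref{l:sum} in $K_1\otimes\R$, after the rescaling of determinant $n^{-1/2}$ which turns $N_1$ into the supremum norm. By \eqref{e:D}, there is a set $P_1\subseteq p_2\cdot\cC_2+p_3\cdot\cC_3$ with pairwise $N_1$-distances greater than $r$ and $|P_1|\gtrsim|y(\delta_2)|\,|y(\delta_3)|$. The translates of $P_2$ by the points of $P_1$ are disjoint, so
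\[
|P_1+P_2|=|P_1|\,|P_2|\gtrsim
\begin{cases}
n^{5/2}&\text{in Case III},\\
n^{3/2}&\text{otherwise}.
\end{cases}
\]
This settles Cases III and IV.

In Cases I and II the chains $\cC_2,\cC_3$ have type (b). As $N_0\le N_1$ on $K_1$, the set $P_1+P_2$ has $N_0$-diameter at most $r$. Apply Lemma \ref{l:sum} once more, after the rescaling of determinant $n^{-3/2}$ associated with $N_0$. By \eqref{e:D4}, there is a set $P_0\subseteq p_4\cdot\cC_4+\cdots+p_7\cdot\cC_7$ with pairwise $N_0$-distances greater than $r$ and $|P_0|\gtrsim n^{4\sigma}$. Therefore
\[
|L_{k_1}(w)|\ge|P_0|\,|P_1+P_2|\gtrsim n^{4\sigma+3/2}=n^\alpha.\qedhere
\]
\end{proof}

It remains to pass from random words to spheres. Given a large radius $n'$, take $n:=\lfloor\varepsilon n'\rfloor$, with $\varepsilon$ so small that the bound on $\ell(w)$ in Proposition \ref{p:lower} implies $\ell(w)\le n'/2$. Let $\Omega$ be the set of words \eqref{e:word} satisfying the conclusion of that Proposition. By Proposition \ref{p:blocks}(i), such a word determines its blocks, and hence
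\[
\sum_{w\in\Omega}\lambda^{-\ell(w)}=\lambda^{-\ell(A_\circ)}\,\PP(w\in\Omega)\ge\varepsilon.
\]
For each $w'\in\cB^*$ fix a shortest lift $g_{w'}\in G$. For a large enough constant $C_2$, the elements
\[
(v,w)\,g_{w'},\qquad\text{where }w\in\Omega,\quad v\in L_{k_1}(w),\quad\ell(w')\le n'-\ell(w)-C_2,
\]
all lie in $B_{G,X}(n')$. They are pairwise distinct: the projection $ww'$ determines $w$ and $w'$ by Proposition \ref{p:blocks}(i), and then $v$ is determined as well. By \eqref{e:count},
\[
|B_{G,X}(n')|\gtrsim\sum_{w\in\Omega}n^\alpha\lambda^{n'-\ell(w)}\gtrsim(n')^\alpha\lambda^{n'}.
\]
Finally, $G$ contains $F$ and so is non-amenable. F{\o}lner's criterion therefore gives $|S_{G,X}(n'+1)|\ge\varepsilon|B_{G,X}(n')|$, which yields the lower bound in Theorem \ref{t:half}. The upper bound follows from Proposition \ref{p:upper}. Theorem \ref{t:half} is proved, and with it Theorem \ref{t:main}.

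\end{document}
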